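\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}\newcommand{\bQ}{\mathbb Q}\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}\newcommand{\sS}{\mathscr S}
\newcommand{\fA}{\mathfrak A}\newcommand{\fS}{\mathfrak S}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\Ga}{\Gamma}\newcommand{\La}{\Lambda}\newcommand{\De}{\Delta}
\newcommand{\Sg}{\Sigma}\newcommand{\ga}{\gamma}\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}\newcommand{\sg}{\sigma}\newcommand{\vp}{\varphi}
\newcommand{\ov}{\overline}\newcommand{\ra}{\rightarrow}
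\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Kos}{Kos}\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Art}{Art}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\disc}{disc}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
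\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}
\title[The plectic conjecture for division algebras]{The plectic conjecture for Shimura varieties of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the plectic conjecture of Nekov\'a\v{r}--Scholl over number fields for two families: compact quaternionic Shimura varieties over totally real fields of degree at least $3$, and unitary Shimura varieties of any rank and signature whose algebra is a division algebra at two places prime to $\ell$. In both cases, the complex of \'etale cohomology with coefficients in $\bZ_\ell$ lifts canonically to the full plectic reflex Galois group. We do not localize at a maximal ideal of the Hecke algebra, so torsion, Eisenstein, and non-tempered classes are included. The lift is compatible with Hecke correspondences, and Frobenius elements act by partial Frobenii.
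\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $F$ be a totally real field of degree $d\geq2$, and let $(G,X)$ be a Shimura datum whose group is the Weil restriction of a connected reductive group $H$ over $F$. Nekov\'a\v{r}--Scholl \cite{NS} conjecture that the cohomology of the resulting Shimura varieties $\Sh_K$ is much more symmetric than the varieties themselves. The absolute Galois group $\Ga_\bQ$ embeds in the \emph{plectic Galois group}
\[
\Aut_F(F\otimes_\bQ\ov\bQ)\cong\Ga_F^d\rtimes\fS_d,
\]
and this larger group still permutes the conjugacy classes of cocharacters of $G$. The stabilizer $\Ga^{[\mu]}$ of the Hodge cocharacter contains the absolute Galois group $\Ga_E$ of the reflex field, usually with infinite index.

\begin{conj*}[{\cite[Conjecture 6.1]{NS}}]
For sufficiently small $K$, the $\Ql$-intersection cohomology complex of the minimal compactification of $\Sh_K$ has a canonical lift from $D^b(\Ga_E,\Ql)$ to $D^b(\Ga^{[\mu]},\Ql)$.
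\end{conj*}

Li-Huerta proved the analogous statement for shtukas over function fields \cite{LH1} and for local Shimura varieties \cite{LH2}. Over number fields, earlier results are of three kinds. First, for Hilbert and quaternionic Shimura varieties, the description of the Galois representations in cohomology \cite{BL,Rei} and Nekov\'a\v{r}'s semisimplicity theorem \cite{Nek} give a non-canonical plectic action with rational coefficients; see also \cite{DS}, and \cite{FN} for cases of semisimplicity for unitary groups. Second, Daniels--van Hoften--Kim--Zhang \cite{DHKZ} construct an action of the \emph{local} plectic group at primes $p\neq\ell$ that split in $F$. Third, Jiang--Pan \cite{JP} construct a global plectic action on the middle-degree locally analytic completed cohomology of Hilbert modular varieties, localized at suitable strongly irreducible representations.

In this paper we prove the conjecture, with integral coefficients, in the following two cases.
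\begin{enumerate}
\item[(Q)] $H=B^\times$ for a quaternion division algebra $B$ over $F$ that is not totally definite. We put $L=F$ and $n=2$.
\item[(U)] $H$ is the unitary group of a central division algebra $B$ of degree $n\geq2$ over a CM quadratic extension $L/F$, with an involution of the second kind. The signatures are arbitrary, but not all definite.
\end{enumerate}
Up to the center, (U) is the setting of Kottwitz's simple Shimura varieties \cite{Kot}. Call a finite place $v$ of $F$ a \emph{division place} if $H_{F_v}$ is the multiplicative group of a central division algebra over $F_v$. Fix a prime $\ell$, and write $s$ for the number of division places prime to $\ell$. We assume throughout that
\begin{equation}\label{eq:hyp}
d+s\geq3\ \text{ in case (Q)},\qquad s\geq2\ \text{ in case (U)}.\tag{$*$}
\end{equation}
For example, (\ref{eq:hyp}) holds for every $\ell$ in case (Q) if $d\geq3$, and in case (U) if there are division places of three different residue characteristics.

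\begin{thmA}
For sufficiently small $K$, the complex $R\Ga(\Sh_{K,\ov\bQ},\bZ_\ell)$ has a canonical lift from $D^b_c(\Ga_E,\bZ_\ell)$ to $D^b_c(\Ga^{[\mu]},\bZ_\ell)$.
\end{thmA}

Our varieties are smooth and projective, so extending scalars to $\Ql$ gives the conjecture. The level at $\ell$ is arbitrary, and $\ell$ may be $2$ or ramified in $L$. The lifts are compatible as $K$ varies.

\begin{thmB}
Let $g$ be in $G(\bA_f)$, and let $K'\subseteq gKg^{-1}$ be open. Pullback and trace along $\Sh_{K'}\ra\Sh_K$ lift to morphisms in $D^b_c(\Ga^{[\mu]},\bZ_\ell)$, compatibly with composition.
\end{thmB}

In particular, the action of $\Ga^{[\mu]}$ on each $H^i(\Sh_{K,\ov\bQ},\bZ/\ell^k)$ commutes with the full Hecke algebra, and $\Ga^{[\mu]}$ acts on completed cohomology in every degree.

Our action factors through a group $\Pi$ built from copies of $\Ga_L$, indexed by a set $\Psi$ of embeddings of $L$, together with all permutations of $\Psi$ that preserve the signature. Let $\vp$ be in $\Psi$, and let $g\in\Ga_L$ be a Frobenius element at a place of degree one over a good prime $p$. The Igusa stack at $p$ provides a \emph{partial Frobenius} operator $y_{\vp,g}$ on cohomology, recalled in \ref{ss:local}. For $p$ split completely in $L$, these are the operators of \cite[Corollary V]{DHKZ}.

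\begin{thmC}
For every $i$, the element $g$ of the $\vp$-th factor of $\Pi$ acts on $H^i(\Sh_{K,\ov\bQ},\bZ_\ell)$ by $y_{\vp,g}$.
\end{thmC}

Thus partial Frobenii for different $\vp$ commute even when they come from different residue characteristics. Over function fields, this is the role of Drinfeld's lemma.

We now sketch the proofs. The argument of \cite{LH1} moves $d$ legs independently on a product of curves, and no such product exists over $\bQ$. Working with automorphic Galois representations $\rho$ instead leads to two difficulties. A lift of a complex is more than an action on its cohomology groups. Moreover, if $\rho$ is residually reducible, then $\rho\boxtimes\rho$ contains $\Ga_L^2$-stable lattices that the transposition does not preserve.

We resolve both by adding ramification. Take many primes $q\equiv1\bmod\ell^N$, twist by the universal nebentypus of $\ell$-power order at each $q$, and let $N\ra\infty$. This deforms our complex to a complex $C$ over a power series ring $\La$. Write $D$ for the dimension of $\Sh_K$. There are four steps.
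\begin{enumerate}[(1)]
\item Wherever one of the nebentypus characters is regular, $C$ is flat and concentrated in degree $D$. This happens on an open set $U\subseteq\Spec\La$ whose complement has codimension equal to the number of auxiliary primes.
\item At characters of finite order in $U$, the group $\Pi$ acts canonically on rational cohomology. The denominators of this action are supported where $\rho$ is reducible.
\item By class field theory and (\ref{eq:hyp}), that locus has codimension at least $2$ in $\Spec\La$. Hence there are no denominators over $U$, by Hartogs's principle.
\item The amplitude of $C$ is $[0,2D]$ however many primes we use. So a derived Hartogs principle gives $C=\tau_{\leq2D}R\Ga(U,H^D(C)[-D])$, and $\Pi$ acts on $C$ itself.
\end{enumerate}
We then specialize to the trivial nebentypus and remove the auxiliary primes by descent. Since the ranks of our complexes need not be bounded in $N$, the limit $C$ is a pro-object in an ultraproduct category, and step (3) must be proved uniformly in $N$.

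\begin{rems*}\hfill
\begin{enumerate}[(1)]
\item We do not treat unitary groups of Hermitian spaces, where endoscopic forms make step (3) fail, or non-compact Shimura varieties. Nor do we lift restriction maps to Shimura subvarieties, which the arithmetic applications in \cite{NS} would require.
\item Our auxiliary primes are those of Taylor--Wiles, although we kill no Selmer group. Patching of complexes is due to Calegari--Geraghty \cite{CG}, and patching with ultrafilters to Scholze \cite{Sch}. Step (1) is a quantitative relative of the vanishing theorem of Caraiani--Scholze \cite{CS}, and it rests on the geometry at $\Ga_1(q)$-level studied in \cite{HR,HLS}. Step (2) uses the argument of Boston--Lenstra--Ribet \cite{BLR}, as in \cite{Nek}, and the observation of Jiang--Pan \cite{JP} that partial operators are determined by the total one on a dense set of automorphic forms. Reducible loci were bounded using class field theory by Skinner--Wiles \cite{SW}, and using Steinberg places by Thorne \cite{Tho}.
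\end{enumerate}
\end{rems*}

\subsection*{Outline}
In \S\ref{s:setup}, we introduce our Shimura varieties and the operators coming from Igusa stacks. In \S\ref{s:vanishing}, we prove the vanishing theorem and collect facts on Galois representations. In \S\ref{s:rational}, we construct the rational plectic action at regular nebentypus, and in \S\ref{s:denominators} we bound its denominators. In \S\ref{s:patching}, we reconstruct the cohomology complex from the middle degree. In \S\ref{s:plectic}, we deduce Theorems A, B, and C.

\subsection*{Notation}
We fix $L\subseteq\ov\bQ\subseteq\bC\cong\Ql$, and we write $\widetilde L$ for the Galois closure of $L$ over $\bQ$. In case (U), $c$ denotes complex conjugation on $L$. Frobenius elements are geometric. Write $\cO$ for the ring of integers in the compositum of all quadratic extensions of $\bQ_\ell$. For a ring $R$, write $R^{\mathrm{ab}}$ for its largest commutative quotient.

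Derived categories are $\infty$-categories. For a profinite group $\Ga$, write $D^b_c(\Ga,\bZ_\ell)$ for the full subcategory of the bounded derived category of pro-$\ell$ abelian groups with continuous $\Ga$-action where the cohomology is finitely generated over $\bZ_\ell$.

\section{Shimura varieties and partial Frobenii}\label{s:setup}
We begin by making the plectic group and its basic representation explicit. Then we recall the operators on cohomology that come from a single prime $p\neq\ell$.

\subsection{}\label{ss:datum}
In case (Q), put $\Phi=\Hom(F,\ov\bQ)$, and let $a_\vp$ be $1$ or $0$ according as $B$ is split or ramified at $\vp\in\Phi$. We use the usual Shimura datum. In case (U), let $\Phi$ be a CM type of $L$, and write $(a_\vp,n-a_\vp)$ for the signature at $\vp\in\Phi$. We use the datum given at $\vp$ by $z\mapsto\mathrm{diag}(z/\ov z,\dotsc,z/\ov z,1,\dotsc,1)$, with $a_\vp$ entries $z/\ov z$. In both cases, the $\vp$-component of $\mu$ is $(1^{a_\vp},0^{n-a_\vp})$. The variety $\Sh_K$ is projective and of abelian type, with dimension $D=\sum_\vp a_\vp(n-a_\vp)>0$.

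Put $\Psi_a=\{\vp\in\Phi\mid a_\vp=a\}$ and $\Psi=\bigcup_{a\geq1}\Psi_a$. The plectic Galois group acts on $L\otimes_\bQ\ov\bQ$ and hence on $\Hom(L,\ov\bQ)$, and $\Ga^{[\mu]}$ is the subgroup preserving $\Psi_a$ for all $a\geq1$. Extend each $\vp\in\Psi$ to some $\sg_\vp\in\Ga_\bQ$. We obtain a homomorphism
\[
\Ga^{[\mu]}\ra\Pi:=\prod_{a\geq1}\Ga_L^{\Psi_a}\rtimes\fS(\Psi_a),
\]
which sends $\ga\in\Ga_E$ to the permutation $\vp\mapsto\ga\vp$ with entries $\sg_{\ga\vp}^{-1}\ga\sg_\vp$. For a set of primes $\Sg$ containing those ramified in $L$, write $\Ga_{E,\Sg}\ra\Pi_\Sg$ for the corresponding groups with ramification restricted to $\Sg$ and $\infty$.

\subsection{}\label{ss:V}
Let $\rho$ be an $n$-dimensional $\ell$-adic representation of $\Ga_L$. Then $\Pi$ acts on
\[
V(\rho)=\bigotimes_{\vp\in\Psi}V_\vp(\rho),\qquad V_\vp(\rho)=(\wedge^{a_\vp}\rho)\big(\tfrac{a_\vp(a_\vp-1)}2\big),
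\]
where the symmetric groups permute the factors. For $g\in\Ga_L$, write $y_{\vp,g}$ for the action of $g$ on the factor $V_\vp(\rho)$. Write $x_{\vp,g}$ for the action on that factor of $\rho(g)$ \emph{viewed as an element of the Lie algebra} $\mathfrak{gl}_n$.

Over any field, $\mathfrak{gl}_n$ generates the algebra of endomorphisms of $\wedge^a$. Indeed, the diagonal matrix units give the projections to the standard lines, and the other matrix units connect these lines. Therefore, if $\rho$ is absolutely irreducible, the monomials in the $x_{\vp,g}$ span $\End V(\rho)$. This holds in any characteristic.

\subsection{}\label{ss:level}
Let $K\subseteq G(\bA_f)$ be neat, and sufficiently small in the sense of \cite[Theorem IV]{DHKZ}. Let $\Sg$ be a finite set of primes containing $2$, $\ell$, and the primes where $L$ or $B$ ramifies, such that $K=K_\Sg\prod_{p\notin\Sg}K_p$ with $K_p$ hyperspecial. After enlarging $\Sg$, the integral canonical model of $\Sh_K$ over $\cO_E[1/\Sg]$ is smooth and proper. Covers obtained by shrinking $K$ at a finite set of primes $Q$ extend to finite \'etale covers away from $Q$ \cite{Kis10,Lov}.

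A \emph{coefficient module} is a pro-$\ell$ abelian group $M$ with a continuous action of $K$ that is trivial on central elements of $G(\bA_f)$. Write $R\Ga(K,M)$ and $H^i(K,M)$ for the cohomology of the associated local system on $\Sh_{K,\ov\bQ}$, and similarly for open subgroups of $K$.

Write $\bT^\Sg$ for the spherical Hecke algebra over $\bZ_\ell$ away from $\Sg$. By Matsushima's formula, it acts semisimply on cohomology with coefficients in a $\Ql$-valued character of finite order. An eigensystem $\pi$ gives an unramified $n$-dimensional representation of the Weil group $W_{L_w}$ for each $w$ outside $\Sg$, namely the base change of the Satake parameter twisted by $|\cdot|^{(1-n)/2}$. We say that $\rho$ \emph{matches} $\pi$ if it is unramified at each such $w$ and has this semisimplification. We choose between the Satake parameter and its dual so that the Eichler--Shimura relation involves $V(\rho)$. Nothing else depends on this convention.

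\subsection{}\label{ss:local}
Let $\fp$ be a place of $\ov\bQ$ above $p\notin\Sg$. The formula for $V(\rho)$ defines a vector bundle $\cV=\bigotimes_\vp\cV_\vp$ on the stack of $L$-parameters of $G_{\bQ_p}$ over $\cO$, with an action of $W_{E_\fp}$.

\begin{thm*}[\cite{DHKZ,FS}]
Let $M$ be a coefficient module on which $K_p$ acts trivially. The ring $\End(\cV)$ acts on $R\Ga(K,M)\otimes\cO$, naturally in $M$ and commuting with Hecke correspondences. The elements of $W_{E_\fp}$ act by the Galois action. A function on the stack of $L$-parameters acts on a Hecke eigenspace over $\Ql$ by its value at the Satake parameter.
\end{thm*}

Indeed, \cite[\S5]{DHKZ} expresses torsion cohomology at infinite level at $p$ as a stalk of the Hecke operator $T_\mu$ applied to a sheaf pushed forward from the Igusa stack to $\mathrm{Bun}_G$. The local system attached to $M$ is pulled back from the Igusa stack, because it comes from prime-to-$p$ level structure. Since $G$ has connected center, $T_\mu$ is the action of $\cV$ under the spectral action \cite[Theorem X.0.1]{FS}, for every $\ell\neq p$. The last assertion follows from \cite[Theorem I.9.6]{FS}.

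We say that $g\in\Ga_L$ is a \emph{good Frobenius} if it is a Frobenius element at a place of $L$ of degree one over a prime $p\notin\Sg$ where $M$ is unramified. For $\vp\in\Psi$, the element $\sg_\vp g\sg_\vp^{-1}$ is a Frobenius at some $\fp$. Write $\ga_{\vp,g}$ for its smallest positive power lying in $\Ga_{\widetilde L}\subseteq\Ga_E$. Then $x_{\vp,g}$, $y_{\vp,g}$, and $\ga_{\vp,g}$ define commuting elements of $\End(\cV)$, so they act on cohomology.

Suppose that $\rho$ matches $\pi$. The Cayley--Hamilton theorem for $\cV$ and $\cV_\vp$, together with Chebotarev's theorem, gives the following on the $\pi$-eigenspace.
\begin{enumerate}[i)]
\item Every $\ga\in\Ga_E$ is killed by its characteristic polynomial on $V(\rho)$.
\item Let $u$ be $x_{\vp,g}$ or $y_{\vp,g}$. Then $u$ is killed by its characteristic polynomial on $V_\vp(\rho)$. For all $z\in\bZ_\ell$, the operator $\ga_{\vp,g}+zu$ is killed by its characteristic polynomial on $V(\rho)$.
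\end{enumerate}

\section{Regular nebentypus characters}\label{s:vanishing}
In this section, we show that twisting by a regular character of an Iwahori subgroup concentrates cohomology in the middle degree. It is essential that we obtain an annihilator independent of the level. We then attach Galois representations to the resulting eigensystems.

\subsection{}\label{ss:vanishing}
Let $q\notin\Sg$ split completely in $\widetilde L$, and let $\fq$ be a place of $\ov\bQ$ above $q$. Using the places $\vp^{-1}(\fq)$ of $L$, identify $K_q$ with $\prod_{\vp\in\Phi}\GL_n(\bZ_q)$. Write $I_q$ for the upper triangular Iwahori subgroup. Let $\La$ be a commutative $\bZ_\ell$-algebra. Characters $\chi_{\vp,i}:\bF_q^\times\ra\La^\times$, for $\vp\in\Phi$ and $1\leq i\leq n$, define a character $\chi$ of $I_q$ through its diagonal entries. Fix $z\in\bF_q^\times$, and put
\[
\de=\prod_{\vp\in\Phi}\prod_{i<j}\big(\chi_{\vp,i}(z)-\chi_{\vp,j}(z)\big).
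\]

\begin{thm*}
Let $K'=K'^qI_q$ be open in $K$. Let $M$ be a finite $\La$-linear coefficient module for $K'$ on which $I_q$ acts by $\chi$. Then $\de^{D^2}$ kills $H^i(K',M)$ for all $i\neq D$.
\end{thm*}

The same conclusion follows for inverse limits of such $M$. The proof occupies \ref{ss:PEL}--\ref{ss:artin}. By Poincar\'e duality, we may assume that $i<D$.

\subsection{}\label{ss:PEL}
First, we reduce to a PEL Shimura variety. In case (U), let $G'$ be the group of unitary similitudes of $B$ with rational multiplier. In case (Q), do the same after extending $B$ to a CM quadratic extension of $F$ in which all places above $q$ split. Then $G'$ has a PEL datum \cite[\S1]{Kot} with the same derived group and the same connected domain $X^+$ as $G$, and $G'(\bQ_q)=\bQ_q^\times\times G(\bQ_q)$.

By weak approximation, every component of $\Sh_{K'}(\bC)$ is the quotient of $X^+$ by $G(\bQ)_+\cap hK'h^{-1}$ for some $h$ with $h_q=1$. Choose a small neat level $K''\subseteq G'(\bA_f^q)$ normalized by $hK'^qh^{-1}$, and write $\Sh'$ for the Shimura variety of $G'$ at level $K''\cdot(\bZ_q^\times\times I_q)$. A component of $\Sh'(\bC)$ is then a finite Galois cover of our component. On this cover, our local system becomes the local system $\cL$ given by $M$ and $\chi$ alone. By Hochschild--Serre, it suffices to show that $\de^D$ kills $H^i(\Sh'_{\ov\bQ},\cL)$ for $i<D$.

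\subsection{}\label{ss:model}
Let $\sS$ be the integral model of $\Sh'$ over $W(\ov\bF_q)$ from \cite[Chapter 6]{RZ}. Via Morita equivalence and duality, its universal $q$-divisible group comes from groups $Y^\vp$ of height $n$, for $\vp\in\Phi$. Each carries a chain $Y_0\ra\dotsb\ra Y_n=Y_0$ of isogenies of degree $q$ whose composite is $q$. The local system $\cL$ is obtained by pushing out the torsors of generators of the kernels along the $\chi_{\vp,i}$. This holds up to reordering and inverting the characters for each $\vp$, which only multiplies $\de$ by a unit.

The local model is a product over $\vp$. Each factor parametrizes subbundles $\omega_i$ of the trivial bundle of rank $n$, for $i\in\bZ/n$, of rank $\dim Y^\vp$, such that $\beta_i(\omega_i)\subseteq\omega_{i-1}$. Here $\beta_i$ is diagonal, with $q$ in the $i$-th entry and $1$ elsewhere. Write $f_i$ for the determinant of $\beta_i:\omega_i\ra\omega_{i-1}$. The strict local ring $R$ of $\sS$ at a closed point is isomorphic to that of the local model at some point $P$, compatibly with the maps $\omega_{Y_i}\ra\omega_{Y_{i-1}}$ \cite[Chapter 3]{RZ}. Every orbit of the Iwahori group scheme on the special fiber contains a point fixed by the diagonal torus \cite{Gor}, so we may take $P$ to be such a point.

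By Oort--Tate \cite{OT}, the kernel of $Y_{i-1}\ra Y_i$ over $R$ is $\Spec R[T]/(T^q-b_iT)$ for some $b_i\in R$. Its module of invariant differentials is $R/b_i$, and it is also the cokernel of $\omega_i\ra\omega_{i-1}$. Hence $b_i$ and $f_i$ differ by a unit. Units of $R$ are $(q-1)$-th powers, so over $R[1/q]$ the sheaf $\cL$ is $M$ twisted by the Kummer sheaves of the $f_i$ with characters $\chi_{\vp,i}$.

\subsection{}\label{ss:stalks}
We use the torus action to bound the nearby cycles.

\begin{lem*}
At every non-ordinary closed point of $\sS_{\ov\bF_q}$, the stalks of the sheaves $R^k\psi\cL$ are killed by $\de$.
\end{lem*}
\begin{proof}
We compute on the local model. At $P$, each $\omega_i$ is spanned by a subset $A_i$ of the standard basis, and $A_i\smallsetminus\{i\}\subseteq A_{i-1}$. If all the $A_i$ are equal, then $f_i(P)\neq0$ for $i\notin A_i$. In that case $n-\dim Y^\vp$ of the kernels are \'etale, and $Y^\vp$ is ordinary. So for some $\vp$ and $i$ we have $A_i\neq A_{i-1}$, which forces $i\in A_i\smallsetminus A_{i-1}$.

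Let $\bG_m$ act by scaling the $i$-th coordinate in this factor. On the standard affine chart around $P$, trivialize $\det\omega_m$ by the Pl\"ucker coordinate of $A_m$. Then $f_m$ is a function of weight $1_{i\in A_{m-1}}-1_{i\in A_m}$. This weight is $-1$ exactly when $m=i$, and the weights sum to zero. Hence exactly one other function $f_j$ has nonzero weight, namely $1$.

The pullback of $\cL$ under the action map is therefore $\cL'\boxtimes\cL$, where $\cL'$ is the Kummer sheaf on $\bG_m$ with character $\chi_{\vp,j}/\chi_{\vp,i}$. This sheaf is lisse over $W(\ov\bF_q)$. By smooth base change, the pullback of $R^k\psi\cL$ is $\cL'\boxtimes R^k\psi\cL$. Restricting to $\bG_m\times\{P\}$, we find that $\cL'\otimes(R^k\psi\cL)_P$ is constant on $\bG_{m,\ov\bF_q}$. Thus $\chi_{\vp,j}(z)/\chi_{\vp,i}(z)$ acts trivially on the stalk.
\end{proof}

\subsection{}\label{ss:artin}
We now finish the proof of Theorem \ref{ss:vanishing}. The model at hyperspecial level is proper \cite[Corollary 4.1.7]{MP}, and $\sS$ is proper over it. So $H^i(\Sh'_{\ov\bQ},\cL)=H^i(\sS_{\ov\bF_q},R\psi\cL)$. The ordinary locus at hyperspecial level is affine, since the Hasse invariant is a section of an ample line bundle. The ordinary locus of $\sS_{\ov\bF_q}$ is finite over it, and hence also affine.

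The sheaf $\cL$ is an iterated extension of $\bF_\ell$-local systems, whose nearby cycles are perverse after shifting by $D$. By Artin vanishing, the compactly supported cohomology of $R\psi\cL$ on the ordinary locus is zero in degrees $i<D$. For such $i$, our group therefore injects into the $i$-th cohomology of the non-ordinary locus. By Lemma \ref{ss:stalks}, this is killed by $\de^{i+1}$.\qed

\subsection{}\label{ss:galois}
Let $Q$ be a finite set of primes as in \ref{ss:vanishing}, and let $K_0(Q)\subseteq K$ have component $I_q$ at each $q\in Q$. Let $\chi$ be a product of $\Ql$-valued characters of the $I_q$ as above, each trivial on the center. We say that $\chi$ is \emph{regular} if, for at least one $q\in Q$, the characters $\chi_{\vp,1},\dotsc,\chi_{\vp,n}$ are distinct for every $\vp$. Then $H^i(K_0(Q),\Ql(\chi))=0$ for $i\neq D$.

\begin{prop*}
Let $\chi$ be regular, and let $\pi$ be an eigensystem of $\bT^{\Sg\cup Q}$ in $H^D(K_0(Q),\Ql(\chi))$. Then $\pi$ is matched by a continuous $\rho_\pi:\Ga_L\ra\GL_n(\Ql)$ with the following properties.
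\begin{enumerate}[a)]
\item It is irreducible.
\item At $w\mid\ell$, it has Hodge--Tate weights $0,\dotsc,n-1$, and it becomes semistable over a finite extension of $L_w$ depending only on $K$.
\item Above a division place prime to $\ell$, the semisimplification of $\rho_\pi|_{W_{L_w}}$ lies in a finite set depending only on $K$.
\item At $w=\vp^{-1}(\fq)$ for $q\in Q$, the eigenvalues of inertia are given via class field theory by the $\chi_{\vp,i}$, or by their inverses. In case (U), the same holds at $w^c$.
\end{enumerate}
\end{prop*}
\begin{proof}
We first find a regular algebraic cuspidal representation $\pi_L$ of $\GL_n(\bA_L)$ with the Satake parameters of $\pi$. In case (Q) it is the Jacquet--Langlands transfer, since regularity rules out one-dimensional representations.

In case (U), we use Labesse's base change identity \cite[Th\'eor\`eme 5.1]{Lab}. Its endoscopic terms vanish because there is a division place; compare \cite[\S5.2]{CH}. It then expresses the alternating trace of $f=\bigotimes f_v$ on cohomology as a linear combination of twisted traces of a transfer $\bigotimes f'_v$. These traces are taken on isobaric sums $\pi_L$ of conjugate self-dual discrete representations, with the infinitesimal character of the trivial representation.

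At $\Sg$, let $f$ be the idempotent of a fixed product subgroup of $K_\Sg$. At $Q$, let it be the idempotent of $\chi$, and let it vary elsewhere. The cohomology lies in one degree by Theorem \ref{ss:vanishing}, so no cancellation occurs. Thus $\pi$ is matched by some $\pi_L$ on which the transfers at $\Sg\cup Q$ have nonzero twisted trace. A transfer from a division algebra has trace zero on properly induced representations, so $\pi_L$ is discrete. Above $q\in Q$, it is a constituent of a principal series of the type given by $\chi$. By regularity and the classification of the residual spectrum, $\pi_L$ is cuspidal. At division places it is generic and not induced, and hence square-integrable.

In both cases, $\pi_L$ has fixed vectors at $\Sg$ under an open subgroup depending only on $K$. Its components there lie in finitely many inertial classes. Its central character also lies in a finite set depending only on $K$, because $\chi$ is trivial on the center. Now b), c), and d) follow from local-global compatibility \cite{Car12,Car14,Ski}. Part a) is \cite[Proposition 3.1]{Tay} in case (Q) and \cite[Corollary B]{TY} in case (U).
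\end{proof}

\section{The rational plectic action}\label{s:rational}
In this section, we fix $Q$ and a regular $\chi$ with values in a finite extension $\cO'$ of $\cO$. We show that every Hecke eigenspace is canonically a module over $\End V(\rho_\pi)$. We first treat most eigensystems of deep level at $\ell$, and then we reach all of them by a density argument.

\subsection{}\label{ss:cramer}
We start with the identity that we will propagate. Let $m_1,\dotsc,m_b$ and $u$ be endomorphisms of a vector space $V$, where $b=(\dim V)^2$. Write $\disc(m)$ for the determinant of the matrix $(\tr m_im_j)$, and write $(c_{ij})$ for its adjugate. Cramer's rule gives
\begin{equation}\label{eq:cramer}
\disc(m)\,u=\sum_{i,j}c_{ij}\tr(um_j)\,m_i.\tag{$\diamond$}
\end{equation}
This is a polynomial identity, so it holds even when the $m_i$ do not form a basis.

We will take $V=V(\rho_\pi)$, with $u$ and the $m_i$ monomials in the $x_{\vp,g}$ and elements of $\Pi$. The coefficients in (\ref{eq:cramer}) are then conjugation-invariant polynomials over $\bZ_\ell$ in finitely many matrices $\rho_\pi(g)$. By Donkin's theorem \cite{Don}, they are polynomials in coefficients of characteristic polynomials of words. By Chebotarev's theorem, as functions of $\pi$ they therefore lie in the image of $\bT^{\Sg\cup Q}$ at each finite level.

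\subsection{}\label{ss:density}
Choose a $K$-stable lattice in $\Lie G_{\bQ_\ell}$. Let $\cK$ be the image of $K_0(Q)$ in its automorphism group, let $\cK(m)$ be the subgroup acting trivially modulo $\ell^m$, and let $K(m)\subseteq K_0(Q)$ be the preimage of $\cK(m)$. Write $H(m)$ for $H^D(K(m),\cO'(\chi))$ modulo torsion. Proposition \ref{ss:galois} applies at these levels too. We call a set of eigensystems \emph{negligible} if its eigenspaces in $H(m)\otimes\Ql$ have total dimension $o([\cK:\cK(m)])$.

\begin{lem*}
Let $r$ be a system of endomorphisms of the $H(m)$ that commutes with $\cK$ and with the trace maps. If $r$ vanishes on all eigenspaces outside a negligible set, then $r=0$.
\end{lem*}
\begin{proof}
For large $m_0$, the ring $R=\cO'[[\cK(m_0)]][1/\ell]$ is a noetherian domain. By Theorem \ref{ss:vanishing}, the perfect complex $R\Ga(K_0(Q),\cO'[[\cK]](\chi))[1/\ell]$ is a single finitely generated $R$-module $M$, placed in degree $D$. Its $\cK(m)$-coinvariants are $H(m)[1/\ell]$. The theorem also bounds the torsion that we discarded uniformly in $m$, so $r$ acts on $M$.

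For nonzero $a\in\cO'[[\cK(m_0)]]$, the kernel of $a$ on $M$ is a quotient of $H^{D-1}(K_0(Q),(\cO'[[\cK]]/a)(\chi))[1/\ell]$, which is zero. So $M$ is torsion-free. By Harris's theorem \cite[Theorem 2.1]{BLLS}, the rank of a finitely generated $R$-module is the limit of the dimensions of its $\cK(m)$-coinvariants divided by $[\cK(m_0):\cK(m)]$. Hence $M/rM$ has the same rank as $M$. Thus $rM$ is torsion, and so it vanishes.
\end{proof}

\subsection{}\label{ss:plancherel}
Our supply of negligible sets comes from the usual limit multiplicity argument.

\begin{lem*}
Let $T$ be a nonzero spherical Hecke operator over $\Ql$ at a prime $p\notin\Sg\cup Q$, whose Satake transform is invariant under unramified twists. Then the eigensystems with $T(\pi)=0$ form a negligible set.
\end{lem*}
\begin{proof}
The operator $T$ is supported on elements of unit reduced norm. Let $h\in G(\bQ_p)$ be such an element. A fixed point of its Hecke correspondence at level $K(m)$ gives an element of $G(\bQ)$ that fixes a point of $X$ and is conjugate into $K(m)hK(m)$. Its characteristic polynomial on $\Lie G$ has bounded coefficients and bounded denominators, and it is congruent modulo $\ell^m$ to that of the identity. For large $m$, this semisimple element is therefore central, which forces $h\in K_p$.

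So for $h\notin K_p$ and large $m$, the Lefschetz number of $h$ is zero. As the cohomology lies in degree $D$, the normalized trace of $(T^*T)^k$ on $H(m)\otimes\bC$ is eventually $(T^*T)^k(1)$. The spectral measures of $T^*T$ thus converge to its distribution under Plancherel measure. The latter has no atom at $0$, because $T$ is a nonzero analytic function on the compact torus of tempered parameters.
\end{proof}

\subsection{}\label{ss:big}
Most eigensystems have large monodromy.

\begin{lem*}
Outside a negligible set of $\pi$, the image of $\Ga_{\widetilde L}\ra\Ga_L^\Psi\ra\PGL_n(\Ql)^\Psi$ is Zariski dense.
\end{lem*}
\begin{proof}
Only finitely many extensions $L'\neq L$ of degree at most $n$ are unramified outside $\Sg\cup Q$. For each one, choose a good Frobenius $g$ with no fixed point on $\Ga_L/\Ga_{L'}$. If $\rho_\pi$ is induced from $L'$, then $\tr\rho_\pi(g)\tr\rho_\pi(g^{-1})=0$. By Lemma \ref{ss:plancherel}, we may assume that $\rho_\pi$ is not induced. Its restriction to every open normal subgroup is then isotypic, and hence irreducible because the Hodge--Tate weights are distinct.

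Write $\cG$ for the Zariski closure in $\PGL_n^\Psi$. The group $\cG^\circ$ is reductive and irreducible in each factor. Thus it is semisimple and has finite index in its normalizer. There are finitely many conjugacy classes of connected semisimple subgroups of $\PGL_n^\Psi$, and the proper ones have smaller rank. So some nonzero conjugation-invariant function on $\PGL_n^\Psi$, independent of $\pi$, vanishes on $\cG$ whenever $\cG$ is proper.

Evaluate this function on Frobenius at one prime $p\notin\Sg\cup Q$ that splits completely in $\widetilde L$. Different elements of $\Psi$ see different places of $F$ above $p$, so we obtain a nonzero Hecke operator. Now apply Lemma \ref{ss:plancherel}.
\end{proof}

\subsection{}\label{ss:BLR}
Write $H[\pi]$ for the $\pi$-eigenspace in $H(m)\otimes\Ql$, for any $m$.

\begin{lem*}
If $\pi$ satisfies the conclusion of Lemma \ref{ss:big}, then $H[\pi]$ is a direct sum of copies of $V=V(\rho_\pi)$ as a representation of $\Ga_E$.
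\end{lem*}
\begin{proof}
Let $\cG$ be the Zariski closure of $\Ga_E$ in $\GL(V)\times\GL(H[\pi])$, and let $\cG_V$ be its image in $\GL(V)$. Then \ref{ss:local}.i) holds for all elements of $\cG$, so the kernel $U$ of $\cG\ra\cG_V$ is unipotent. The group $\cG_V^\circ$ agrees up to scalars with the image of $\SL_n^\Psi$, and $V$ is a minuscule representation of it. Choose a Levi section $\cG_V\subseteq\cG$ and a maximal torus $T$ of $\cG_V$. Every weight of $H[\pi]$ is a weight of $V$. Hence $H[\pi]=V\otimes M$ for a representation $M$ of $\cG_V/\cG_V^\circ$.

Suppose that $u\in U$ commutes with $T$, and take $t\in T$ with distinct eigenvalues on $V$. Then $tu$ is semisimple on $H[\pi]$ by \ref{ss:local}.i), so $u=1$. Thus $\Lie U$ has no zero weight. But it is a subrepresentation of $\End V\otimes\End M$, all of whose irreducible constituents have a zero weight. Therefore $U=1$.

Every component of $\cG_V$ contains some $\ga$ that normalizes a Borel pair. It commutes with the sum $\lambda$ of the positive coroots. The eigenvalues of $\ga\lambda(z)$ on $V$ are monomials in $z$, and the one of highest degree occurs only on the highest weight line. Its product with any eigenvalue of $\ga$ on $M$ must again be one of these monomials, by \ref{ss:local}.i). So $\ga$ acts trivially on $M$.
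\end{proof}

\subsection{}\label{ss:rigid}
Next, we locate the operators of \ref{ss:local} in this decomposition.

\begin{lem*}
Fix $\vp\in\Psi$ and a good Frobenius $g$, and let $u$ be $x_{\vp,g}$ or $y_{\vp,g}$. Outside a negligible set of $\pi$, the operator $u$ acts on $H[\pi]=V(\rho_\pi)\otimes M$ as $u\otimes1$.
\end{lem*}
\begin{proof}
The eigenvalues of $u$ on $V_\vp(\rho_\pi)$ are indexed by subsets $A$ of size $a_\vp$ of the eigenvalues of $\rho_\pi(g)$. Each eigenvalue of $\ga_{\vp,g}$ on $V(\rho_\pi)$ is a fixed power of the product over such an $A$, multiplied by a quantity that involves only the other places of $F$ above $p$. By Lemma \ref{ss:plancherel}, we may assume that different $A$ give different eigenvalues of $u$ and disjoint sets of eigenvalues of $\ga_{\vp,g}$.

By \ref{ss:local}.ii), the operator $u$ on $H[\pi]$ is then semisimple, and each joint eigenvalue of $(\ga_{\vp,g},u)$ on $H[\pi]$ occurs on $V(\rho_\pi)$. So $u$ and $u\otimes1$ act by the same scalar on every generalized eigenspace of $\ga_{\vp,g}$.
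\end{proof}

\subsection{}\label{ss:rational}
We now remove the negligible exceptions.

\begin{thm*}
For every eigensystem $\pi$, there is a unique algebra homomorphism $\End V(\rho_\pi)\ra\End H[\pi]$ that sends $x_{\vp,g}$ to $x_{\vp,g}$ for all $\vp$ and all good Frobenii $g$. It also sends $y_{\vp,g}$ to $y_{\vp,g}$, and it is compatible with the actions of $\Ga_E$.
\end{thm*}
\begin{proof}
Since $\rho_\pi$ is irreducible and good Frobenii are dense, \ref{ss:V} provides monomials $m_i$ in these $x_{\vp,g}$ that form a basis of $\End V(\rho_\pi)$. This proves uniqueness. Let $u$ be any monomial in the $x_{\vp,g}$, the $y_{\vp,g}$, and elements of $\Ga_E$. By \ref{ss:cramer}, the difference of the two sides of (\ref{eq:cramer}) defines a system of endomorphisms of the $H(m)$. It involves finitely many operators, so it vanishes outside a negligible set by \ref{ss:big}--\ref{ss:rigid}. By Lemma \ref{ss:density}, it is zero.

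As $\disc(m)$ is nonzero at $\pi$, the linear map $\End V(\rho_\pi)\ra\End H[\pi]$ given by $m_i\mapsto m_i$ sends every such $u$ to $u$. In particular, it is an algebra homomorphism.
\end{proof}

The conjugates of $x_{\vp,g}$ under $\Aut(\cO/\bZ_\ell)$ also satisfy \ref{ss:local}.ii), so we may allow them in $u$. It follows that they agree with $x_{\vp,g}$ on $H[\pi]$. Thus the operators $x_{\vp,g}$ on cohomology with regular nebentypus are defined over $\bQ_\ell$.

\section{Denominators}\label{s:denominators}
In this section, we let the auxiliary primes vary in a sequence. Theorem \ref{ss:rational} gives an action of $\Pi$ on a vector space containing a natural lattice. We show that the failure of $\Pi$ to preserve this lattice is supported in codimension $2$, uniformly along the sequence.

\subsection{}\label{ss:blocks}
Fix a nonprincipal ultrafilter on the positive integers $N$. The words ``almost all $N$'' refer to it. Also fix a generator of $\bZ_\ell(1)$. An \emph{auxiliary prime} $q$ is a sequence of primes $q_N\equiv1\bmod\ell^N$ with places $\fq_N$ as in \ref{ss:vanishing}. The $\ell^N$-th power residue symbol gives surjections $\log:\bF_{q_N}^\times\ra\bZ/\ell^N$. For $\beta\in\widetilde L^\times$, write $\kappa_q(\beta)\in\bZ_\ell$ for the limit of $\log(\beta\bmod\fq_N)$ along the ultrafilter.

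By (\ref{eq:hyp}) and Dirichlet's theorem, there are $\al_1,\al_2\in L^\times$ that are units away from the division places prime to $\ell$ and are multiplicatively independent. In case (U), we can and do require that $\al_1,\al_2,\al_1^c,\al_2^c$ are multiplicatively independent.

\begin{defn*}
A \emph{block} consists of such $\al_1,\al_2$, an element $\vp_0\in\Phi$, and $2D+2$ termwise distinct auxiliary primes. We require that two of them, $q^1$ and $q^2$, satisfy
\[
\kappa_{q^i}(\vp_0\al_j)\neq0\iff i=j,
\]
as well as $\kappa_{q^i}(\vp_0\al_j^c)=0$ for all $i$ and $j$ in case (U).
\end{defn*}

By Kummer theory, the $\ell$-power roots of $k$ multiplicatively independent elements of $\widetilde L^\times$ generate an extension of $\widetilde L(\mu_{\ell^\infty})$ whose group is open in $\bZ_\ell(1)^k$. So Chebotarev's theorem provides arbitrarily many pairwise disjoint blocks.

\subsection{}\label{ss:lattices}
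For an auxiliary prime $q$, put $\De_q=(\bZ_\ell^n/\bZ_\ell)^\Phi$, where $\bZ_\ell$ is embedded diagonally. We write this group multiplicatively, with generators $t_{q,\vp,i}$, and we put
\[
\de_q=\prod_{\vp\in\Phi}\prod_{i<j}(t_{q,\vp,i}-t_{q,\vp,j})\in\bZ_\ell[[\De_q]].
\]
Let $J$ be a finite set of pairwise disjoint blocks. Write $Q_J$ for its set of auxiliary primes and $Q_{J,N}$ for their $N$-th terms. Put $\De_J=\prod_{q\in Q_J}\De_q$. The ring $\La_J=\bZ_\ell[[\De_J]]$ is a power series ring over $\bZ_\ell$, with maximal ideal $\fm$. Put $\La_{J,N}=\bZ_\ell[\De_J/\ell^N]$, so that $\La_J/\fm^k=\La_{J,N}/\fm^k$ for $N\geq k$.

The characters $z\mapsto t_{q,\vp,i}^{\log z}$ make $\La_{J,N}$ a coefficient module for $K_0(Q_{J,N})$. Write $E_{J,N}$ for its induction to $K$. Then $E_{J,N}=\bigotimes_{j\in J}E_{j,N}$. Augmentation and trace give surjections $E_{j,N}\ra\bZ_\ell$, and hence $E_{J',N}\ra E_{J,N}$ for $J\subseteq J'$.

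Write $H^{\mathrm{reg}}_{J,N}$ for the image of $H^D(K,E_{J,N})$ in $\bigoplus_\chi H^D(K_0(Q_{J,N}),\Ql(\chi))$, where $\chi$ runs over the regular characters of $\De_J/\ell^N$. Call an eigensystem \emph{relevant} if its reduction agrees, at all but finitely many places, with one of the finitely many eigensystems in $H^*(K,\bF_\ell)\otimes\ov\bF_\ell$. The relevant eigensystems cut out a direct summand $H_{J,N}$ of $H^{\mathrm{reg}}_{J,N}$.

By Theorem \ref{ss:rational}, the group $\Pi_{\Sg\cup Q_{J,N}}$ acts continuously on $H_{J,N}[1/\ell]$, extending the action of $\Ga_E$. This action is given by (\ref{eq:cramer}). So it is defined over $\bQ_\ell$, and it is respected by every map that commutes with the Hecke operators and the $x_{\vp,g}$. In particular, it is respected by the maps for $J\subseteq J'$. Write $H^+_{J,N}$ for the lattice generated by $\Pi\cdot H_{J,N}$.

The theorem also defines $x_{\vp,g}$ on $H_{J,N}[1/\ell]$ for \emph{all} $g\in\Ga_L$. These operators preserve $H_{J,N}$, by continuity from the case of good Frobenii.

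\subsection{}\label{ss:inertia}
We need to control inertia at $\ell$ in the abelianization of an order. The following argument adapts the ramification bounds of Fontaine \cite{Fon} and Caruso--Liu \cite{CL}.

\begin{lem*}
Let $w\mid\ell$, let $L'/L_w$ be finite, let $h\geq1$, and let $g$ lie in the inertia group $I_w$. There is a monic $P\in\bZ_\ell[T]$ with the following property. Let $W$ be a $\bQ_\ell$-representation of $\Ga_{L_w}$ that becomes semistable over $L'$ with weights in $[0,h]$. Let $R\subseteq\End W$ be a subring, finite over $\bZ_\ell$, containing the image of $\Ga_{L_w}$. Then $P(g)=0$ in $R^{\mathrm{ab}}$.
\end{lem*}
\begin{proof}
Let $L'_\infty$ be obtained from $L'$ by adjoining a compatible system of $\ell$-power roots of a uniformizer. Its absolute Galois group $\Ga_\infty$ is that of $k((u))$, where $k$ is the residue field. Let $M$ be a lattice in a semistable representation of the inertia group of $L'$, with weights in $[0,h]$. By \cite[Lemma 2.1.15]{Kis06}, over $\ov k((u))$ we can identify $M/\ell$ or its dual with the set of solutions of $\xi^{(\ell)}=A\xi$. Here $\xi^{(\ell)}$ is the coordinatewise $\ell$-th power, and $A$ and $u^bA^{-1}$ are integral matrices, where $b$ is $h$ times the absolute ramification index of $L'$.

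Every nonzero solution has valuation at most $b/(\ell-1)\leq b$. Suppose that an integral vector $\xi$ solves the equation up to an error $\epsilon$ of valuation greater than $2b$. Iterating $\eta\mapsto A^{-1}(\epsilon+\eta^{(\ell)})$ gives an exact solution $\xi+\eta$ over the same field, with $\eta$ of valuation greater than $b$. Hence the splitting field has Fontaine's property $(P_m)$ for $m>2b$. By \cite[Proposition 1.5]{Fon}, its upper ramification breaks are bounded in terms of $b$. So a fixed upper ramification subgroup $\Ga'\subseteq\Ga_\infty$ acts trivially on every $M/\ell$.

The Galois closure of $L'_\infty/L'$ has group open in $\bZ_\ell\rtimes\bZ_\ell^\times$, so the largest abelian subextension of $L'_\infty/L'$ is finite. Local class field theory for $k((u))$ and $L_w$ now shows that $\Ga'$ has open image in $\cO_{L_w}^\times$.

Let $R_0$ be the closure of the image of $\bZ_\ell[I_w]$ in the product of all $\End W$. Its image in any finite product is a lattice $M$ as above, under left multiplication. By compactness, $\Ga'$ maps into $1+\ell R_0$. Let $R_1$ be the largest profinite quotient ring of $R_0$ in which $I_w$ acts through $\cO_{L_w}^\times$. Then $R_1/\ell$ is finite, so $R_1$ is finite over $\bZ_\ell$. Every map $R_0\ra R^{\mathrm{ab}}$ factors through $R_1$, so any monic $P$ killing $g$ in $R_1$ works.
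\end{proof}

\subsection{}\label{ss:CFT}
Fix a nonempty $J$. The relevant $\rho_\pi$ have finitely many semisimplified reductions, independently of $N$. Let $L_1/L$ be a finite Galois extension that trivializes all of them. Then each relevant $\rho_\pi$ factors through $\Gal(L_{1,N}/L)$, where $L_{1,N}$ is the maximal pro-$\ell$ extension of $L_1$ unramified outside $\Sg\cup Q_{J,N}$ and $\infty$. By class field theory and Burnside's basis theorem, this group has $r$ topological generators, with $r$ independent of $N$.

Write $\bT_N$ for the image of $\bT^{\Sg\cup Q_{J,N}}\otimes\La_{J,N}$ in $\End H_{J,N}$. It is reduced and finite flat over $\bZ_\ell$. Put $W(\rho)=\bigoplus_{0<j<n}\wedge^j\rho$. Write $R_N$ for the $\bT_N$-algebra generated by $\Ga_L$ in $\prod\End W(\rho_\pi)$, where the product runs over the $\Ql$-points of $\bT_N$.

Let $\al\in L^\times$ be a unit away from the division places prime to $\ell$. For a nonempty proper subset $A\subset\{1,\dotsc,n\}$, put $t_{q,\vp,A}=\prod_{i\in A}t_{q,\vp,i}$. Consider the elements
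\[
b=\prod_{q\in Q_J}\prod_{\vp\in\Phi}t_{q,\vp,A}^{\kappa_q(\vp\al)}\,t_{q,\vp,A'}^{\kappa_q(\vp\al^c)}\in\De_J,
\]
indexed by all choices of such subsets $A$ and $A'$ for each pair $(q,\vp)$. In case (Q), omit $A'$ and the second factor. Define $b_N\in\De_J/\ell^N$ in the same way, using $\log$ in place of $\kappa_q$.

\begin{lem*}
There is a monic $P_\al\in\bZ_\ell[T]$, independent of $N$ and $J$, such that $f_{\al,N}:=\prod_bP_\al(b_N)$ vanishes in $R_N^{\mathrm{ab}}$.
\end{lem*}
\begin{proof}
Artin reciprocity gives $\prod_w\Art_w(\al)=1$ in $R_N^{\mathrm{ab}}$. The terms outside $\Sg\cup Q_{J,N}$ and $\infty$ are trivial. We claim that, for $w$ above $\Sg$ or $\infty$, the element $\Art_w(\al^{-1})$ satisfies a monic equation over $\bZ_\ell$ independent of $N$ and $J$. Above $\ell$, this follows from Lemma \ref{ss:inertia} and Proposition \ref{ss:galois}.b). At the other division places, it follows from Proposition \ref{ss:galois}.c). At the remaining finite places, the image of $\cO_{L_w}^\times$ in $\Gal(L_{1,N}/L)^{\mathrm{ab}}$ has bounded order. At infinite places, the order is at most $2$.

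Hence $\prod_{w\mid Q_{J,N}}\Art_w(\al)$ is a root of a fixed monic $P_\al$. By Proposition \ref{ss:galois}.d), its factor at $w=\vp^{-1}(\fq_N)$ is a root of $\prod_A(T-t_{q,\vp,A}^{\log\vp\al})$, and similarly at $w^c$. Inversion does not matter here, since it replaces $A$ by its complement. Adjoin a universal root $T_w$ of each of these polynomials to $\La_{J,N}$. The resulting finite free algebra maps to $R_N^{\mathrm{ab}}$, and $P_\al(\prod_wT_w)$ maps to zero. This element divides its norm, which is $f_{\al,N}$.
\end{proof}

\subsection{}\label{ss:conductor}
Next, we convert this into a bound on denominators.

\begin{prop*}
There is an integer $a$, independent of $N$, such that $f_{\al,N}^a$ kills $H^+_{J,N}/H_{J,N}$.
\end{prop*}
\begin{proof}
Let $Z$ be the ring of conjugation-invariant functions on $\GL_n^r$ over $\bZ_\ell$. It is noetherian, and $\GL_n^r\ra\Spec Z$ is surjective \cite{Ses}. View points of $\GL_n^r$ as representations of the free group on $r$ letters. Let $\mathfrak i\subseteq Z$ be generated by all $\disc(m)$, where the $m_i$ are monomials in the $x_{\vp,g}$ for words $g$. Let $\mathfrak j\subseteq Z$ consist of the functions that vanish at all reducible geometric points. By \ref{ss:V}, we have $\mathfrak j\subseteq\sqrt{\mathfrak i}$. Hence $\mathfrak j^{a_0}\subseteq\mathfrak i$ for some $a_0$.

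Choose $r$ elements of $\Ga_L$ that generate $\Gal(L_{1,N}/L)$ topologically. As in \ref{ss:cramer}, they define a homomorphism $Z\ra\bT_N$. Applying (\ref{eq:cramer}) with $u\in\Pi$ shows that $\mathfrak i\bT_N$ kills $H^+_{J,N}/H_{J,N}$.

Since $R_N$ is finite over $\bZ_\ell$, it is spanned over $\bT_N$ by words. So Lemma \ref{ss:CFT} gives an equation
\[
f_{\al,N}=\sum_iz_i\,g_i(g'_ig''_i-g''_ig'_i)g'''_i
\]
in $R_N$, with $z_i\in\bT_N$ and words $g_i,g'_i,g''_i,g'''_i$. Take determinants on $W$. The right side becomes a polynomial in the $z_i$ with coefficients in $Z$. If $\rho$ is reducible, then $W(\rho)$ contains a stable line, on which every commutator acts by zero. So these coefficients lie in $\mathfrak j$. Therefore $f_{\al,N}^{\dim W}\in\mathfrak j\bT_N$, and we may take $a=a_0\dim W$.
\end{proof}

\subsection{}\label{ss:height}
Put $f_\al=\prod_bP_\al(b)\in\La_J$. For every $k$, it is congruent to $f_{\al,N}$ modulo $\fm^k$ for almost all $N$. If $J\subseteq J'$, then the element $f_\al$ for $J'$ maps to a power of the one for $J$.

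\begin{lem*}
If $\al_1,\al_2$ belong to a block in $J$, then every prime of $\La_J$ containing $f_{\al_1}$ and $f_{\al_2}$ has height at least $2$.
\end{lem*}
\begin{proof}
It suffices to show that every prime containing $\ell$, $f_{\al_1}$, and $f_{\al_2}$ has height at least $3$. Modulo $\ell$, each $P_\al(b)$ is a unit times a power of $b-1$. So such a prime contains $b_1-1$ and $b_2-1$ for some $b_i$ attached to $\al_i$. By the definition of a block, the component of $b_j$ at $(q^i,\vp_0)$ is nontrivial exactly when $i=j$. Hence $b_1$ and $b_2$ are $\bZ_\ell$-linearly independent, and $\bF_\ell[[\De_J/\langle b_1,b_2\rangle]]$ has codimension $3$ in $\La_J$.
\end{proof}

\section{Patching and derived categories}\label{s:patching}
In this section, we pass to the limit in $N$. We first describe the category in which the limit exists and explain how to return from it. Then we recover the whole complex $R\Ga(K,\bZ_\ell)$, with its Galois action, from the modules $H_{J,N}$.

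\subsection{}\label{ss:categories}
Let $\Ga_\bullet=(\Ga_N)$ be a sequence of profinite groups. Write $\cA(\Ga_\bullet)$ for the category of sequences $(M_N)$ of discrete $\ell$-primary $\Ga_N$-modules, where morphisms are defined for almost all $N$ and are identified if they agree for almost all $N$. It is abelian. By Yoneda's description, its $\Ext$ groups are the ultraproducts of the usual ones. Put
\[
\fA(\Ga_\bullet)=\Ind(\Pro(\cA(\Ga_\bullet))).
\]
The functors $D^b(\cA)\ra D^b(\Pro\cA)\ra D^b(\fA)$ are fully faithful \cite[Theorem 15.3.1]{KS}. Restriction along a sequence of homomorphisms is exact and faithful on $\fA$. For an endomorphism $f$ of an object $Y$, write $Y[1/f]$ for the ind-object $Y\xrightarrow fY\xrightarrow f\dotsb$.

We call an object of $\fA(\Ga_\bullet)$ \emph{finite} if, after forgetting the group actions, it is isomorphic to the pro-system of constant sequences $(M/\ell^k)_k$ for a finitely generated $\bZ_\ell$-module $M$.

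\subsection{}\label{ss:descent}
Let $A_0,\dotsc,A_e$ be finite sets of blocks, with all the blocks pairwise disjoint and $e\geq\#\Psi$. For $I\subseteq\{0,\dotsc,e\}$, put $A_I=\bigcup_{i\in I}A_i$. Let $\Ga$ be $\Pi$ or $\Ga_E$. For any set of blocks $A$, write $\Ga(A)$ for the sequence $(\Ga_{\Sg\cup Q_{A,N}})_N$.

\begin{prop*}
The natural functor
\[
D^b_c(\Ga_\Sg,\bZ_\ell)\ra\varprojlim_{I\neq\varnothing}D^b(\fA(\Ga(A_I)))
\]
is fully faithful. Its essential image consists of the objects with finite cohomology.
\end{prop*}
\begin{proof}
Fix $N$ and a finite $\ell$-primary $\Ga_\Sg$-module $M$. We claim that the cube $I\mapsto R\Ga(\Ga(A_I)_N,M)$, including $I=\varnothing$, is Cartesian. By Hochschild--Serre, we may replace $\Pi$ with $\Ga_L^\Psi$. For a single number field, these groups compute the \'etale cohomology of rings of $S$-integers \cite[II.2.9]{Mil}. By excision, the cone of the map from the term for $\varnothing$ to the term for $I$ is then the direct sum of the cones for the $i\in I$. Apply this to each factor in turn. It filters our cube by sums of cubes, each of which involves at most $\#\Psi$ indices $i$. Each of these is constant in some direction, and hence Cartesian.

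The $\Ext$ groups between finite $\Ga_\Sg$-modules are finite, so they equal their own ultrapowers. The claim thus gives full faithfulness on finite modules. For the pro-systems $(M/\ell^j)_j$ and $(M'/\ell^k)_k$, the complex of maps is $R\varprojlim_k\varinjlim_jR\Hom(M/\ell^j,M'/\ell^k)$. These operations commute with finite limits, so full faithfulness follows in general.

By d\'evissage, it remains to show that a compatible system $(Y_I)$ of finite objects lies in the image. Suppose that an exact faithful functor sends an ind-object to a constant one. Then some term of the ind-system surjects onto that ind-object. The same applies to the kernel of this surjection, so the ind-object is constant. By this and its dual, $Y_I$ is the pro-system of the $Y_I/\ell^k$, and these lie in $\cA(\Ga(A_I))$.

Thus $Y_I/\ell^k$ is a sequence of modules of one fixed finite order. Comparing $I=\{0\}$ with $I=\{1\}$ shows that they are unramified at all auxiliary primes. By Hermite--Minkowski, there are finitely many $\Ga_\Sg$-modules of that order. So the sequence is constant for almost all $N$, as are the transition maps.
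\end{proof}

\subsection{}\label{ss:complexes}
Let $A$ be a finite set of pairwise disjoint blocks, and let $J\subseteq A$. For $N\geq k$, the module $E_{J,N}/\fm^k$ gives a local system on the model of $\Sh_K$ over $\cO_E[1/\Sg Q_{A,N}]$. Take the sections of its Godement resolution over the universal cover of this base, and truncate above degree $2D$. By smooth proper base change and \cite[II.2.9]{Mil}, the result is a complex of discrete $\Ga_E(A)_N$-modules representing $R\Ga(K,E_{J,N}/\fm^k)$.

As $N$ and $k$ vary, we obtain a complex $C_J$ in $\fA(\Ga_E(A))$ with an action of $\La_J$. There are compatible maps $C_{J'}\ra C_J$ for $J\subseteq J'$, and $C_\varnothing$ is the image of $R\Ga(K,\bZ_\ell)$. Write $H_J$, $H_J^{\mathrm{reg}}$, and $H_J^+$ for the pro-objects obtained by reducing the modules of \ref{ss:lattices} modulo $\fm^k$.

\begin{lem*}
Let $q$ be in $Q_J$.
\begin{enumerate}[a)]
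\item For every finitely generated $\La_J$-module $M$, the complex $M\otimes^L_{\La_J}C_J$ has cohomology only in degrees $[0,2D]$. After inverting $\de_q$, it has cohomology only in degree $D$.
\item There is a natural isomorphism $H^D(C_J)[1/\de_q]\cong H_J^{\mathrm{reg}}[1/\de_q]$.
\end{enumerate}
\end{lem*}
\begin{proof}
We form the tensor product using a finite free resolution of $M$. By Artin--Rees, the pro-systems $(\Tor_i(M,\La_J/\fm^k))_k$ vanish for $i>0$. So $M\otimes^LC_J$ is represented by the complexes $R\Ga(K,E_{J,N}\otimes_{\La_J}M/\fm^k)$, and a) follows from Theorem \ref{ss:vanishing}.

For b), the same theorem shows that $M\mapsto H^D(K,E_{J,N}\otimes M)$ is exact on finitely generated $\La_{J,N}$-modules, up to errors killed by a fixed power of $\de_q$. Hence such a power kills the kernel and cokernel of $H^D(K,E_{J,N})/\fm^k\ra H^D(K,E_{J,N}/\fm^k)$, as well as the torsion of $H^D(K,E_{J,N})$. Finally, $\de_q$ vanishes at every non-regular character. So a fixed power of $\de_q$ kills the kernel of the surjection $H^D(K,E_{J,N})\ra H^{\mathrm{reg}}_{J,N}$.
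\end{proof}

\subsection{}\label{ss:reconstruct}
For an object $Y$ of $\fA(\Ga_\bullet)$ with an action of $\La_J$, consider the \v Cech complex
\[
\check C_J(Y)=\Big[\bigoplus_{q\in Q_J}Y[1/\de_q]\ra\bigoplus_{\{q,q'\}\subseteq Q_J}Y[1/\de_q\de_{q'}]\ra\dotsb\Big],
\]
starting in degree $0$. Choose a basis of each $\De_q$, and write $\Kos_J$ for the resulting Koszul resolution of $\bZ_\ell$ over $\La_J$. Now let $Y=(Y_J)$ be a family of such objects for $\varnothing\neq J\subseteq A$, with compatible $\La_{J'}$-linear maps $Y_{J'}\ra Y_J$. Put
\[
\cR_A(Y)=\tau_{\geq0}\Tot_{\varnothing\neq J\subseteq A}\Big(\Kos_J\otimes_{\La_J}\tau_{\leq2D}\big(\check C_J(Y_J)[-D]\big)\Big).
\]
Here $\Tot$ is the total complex of the punctured cube, with the term for $J$ shifted by $[\#J-1]$. This construction commutes with restriction of groups, and it depends only on the localizations of $Y_J$ at nonempty products of the $\de_q$.

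\begin{thm*}
Suppose that $\#A\geq2D+2$. There is a zigzag of quasi-isomorphisms of complexes in $\fA(\Ga_E(A))$ between $\cR_A((H_J)_J)$ and $C_\varnothing$, compatible with enlarging $A$.
\end{thm*}
\begin{proof}
Let $J$ be nonempty. The $\de_q$ for $q\in Q_J$ involve disjoint sets of variables and are nonzero modulo $\ell$, so they form a regular sequence. The fiber of $C_J\ra\check C_J(C_J)$ is therefore the ind-system of the complexes
\[
\La_J/(\de_q^a)_{q\in Q_J}\otimes^LC_J[-\#Q_J].
\]
By Lemma \ref{ss:complexes}.a), it lies in degrees at least $\#Q_J\geq2D+2$. Hence $C_J\ra\tau_{\leq2D}\check C_J(C_J)$ is a quasi-isomorphism. The lemma also shows that
\[
\check C_J(C_J)\leftarrow\check C_J(\tau_{\leq D}C_J)\ra\check C_J(H_J^{\mathrm{reg}})[-D]
\]
are quasi-isomorphisms. Thus $\cR_A((H_J^{\mathrm{reg}})_J)$ is identified with $\tau_{\geq0}\Tot(\Kos_J\otimes C_J)$.

Next, $\Kos_J\otimes C_J$ computes cohomology with coefficients in $\bigotimes_{j\in J}\ov E_j$, where $\ov E_j=\bZ_\ell[K/K_0(Q_{j,N})]$. So the cone of $\Tot(\Kos_J\otimes C_J)\ra C_\varnothing$ computes cohomology with coefficients in
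\[
\bigotimes_{j\in A}\big[\ov E_j\ra\bZ_\ell\big]\simeq\Big(\bigotimes_{j\in A}\ker(\ov E_j\ra\bZ_\ell)\Big)[\#A].
\]
This cohomology lies in degrees at most $2D-\#A\leq-2$. Therefore $\cR_A((H_J^{\mathrm{reg}})_J)\simeq C_\varnothing$.

This zigzag is natural for endomorphisms of the diagram $(C_J)_{J\subseteq A}$ in the derived category, with or without Galois actions. For each $N$, choose an element of $\bT^{\Sg\cup Q_{A,N}}$ that acts as the identity on $H^*(K,\bZ_\ell)$ and as the projection to $H_{J,N}$ on every $H^{\mathrm{reg}}_{J,N}$. It exists because the Hecke algebra of these modules is finite over $\bZ_\ell$. By naturality, the complementary summands contribute an acyclic complex to $\cR_A$.
\end{proof}

\section{The plectic conjecture}\label{s:plectic}
We now combine the bound on denominators from \S\ref{s:denominators} with the reconstruction from \S\ref{s:patching}. Throughout, fix $A_0,\dotsc,A_e$ as in \ref{ss:descent}, each containing at least $2D+2$ blocks. Write $\mathbf f$ for the finite family of elements $f_\al$, as $\al$ runs over the $\al_1$ and $\al_2$ of all these blocks.

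\subsection{}\label{ss:hartogs}
First, we remove the denominators. Let $J$ be a nonempty set of our blocks, and let $\de$ be a nonempty product of elements $\de_q$ with $q\in Q_J$.

\begin{prop*}
The sequence
\[
0\ra H_J[1/\de]\ra\bigoplus_{f\in\mathbf f}H_J^+[1/\de f]\ra\bigoplus_{\{f,f'\}\subseteq\mathbf f}H_J^+[1/\de ff']
\]
is exact. Consequently, $H_J[1/\de]$ lifts to $\fA(\Pi(J))$, compatibly with the action of $\La_J$ and with changing $\de$ and $J$.
\end{prop*}
\begin{proof}
Let $f=f_\al$. The cokernel of $H_{J,N}/\fm^k\ra H^+_{J,N}/\fm^k$ is a quotient of $H^+_{J,N}/H_{J,N}$, and its kernel is a quotient of $\Tor_1(H^+_{J,N}/H_{J,N},\La_J/\fm^k)$. By Proposition \ref{ss:conductor}, both are killed by $f_{\al,N}^a$ and by $\fm^k$. So they are killed by $f^a$ for almost all $N$. Hence $H_J[1/f]=H_J^+[1/f]$, and we may replace $H_J^+$ by $H_J$ in our sequence.

By Lemma \ref{ss:height}, the cohomological Koszul complex over $\La_J$ on any powers of the elements of $\mathbf f$ has cohomology only in degrees at least $2$. By Lemma \ref{ss:complexes}.a), its tensor product with $C_J[1/\de]$ lies in degrees at least $D+2$. But $H_J[1/\de][-D]$ is a direct summand of $C_J[1/\de]$ in the derived category. Passing to the ind-system over the powers gives exactness. The last two terms of the sequence, and the map between them, lie in $\fA(\Pi(J))$, so the kernel does too.
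\end{proof}

\subsection{}\label{ss:main}
We obtain the following refinement of Theorem A.

\begin{thm*}
The complex $R\Ga(K,\bZ_\ell)$ has a canonical lift from $D^b_c(\Ga_{E,\Sg},\bZ_\ell)$ to $D^b_c(\Pi_\Sg,\bZ_\ell)$.
\end{thm*}
\begin{proof}
For nonempty $I$, Proposition \ref{ss:hartogs} lifts $\cR_{A_I}((H_J)_J)$ to a complex $Y_I$ in $\fA(\Pi(A_I))$. For $I\subseteq I'$, the inclusion of punctured cubes gives compatible maps from the inflation of $Y_I$ to $Y_{I'}$. After restricting to $\Ga_E$, Theorem \ref{ss:reconstruct} identifies this system with the image of $R\Ga(K,\bZ_\ell)$. Restriction is exact and faithful, so these maps are quasi-isomorphisms and the $Y_I$ have finite cohomology.

Proposition \ref{ss:descent} for $\Pi$ shows that $(Y_I)$ comes from an object $Y$ of $D^b_c(\Pi_\Sg,\bZ_\ell)$. The same proposition for $\Ga_E$ turns our identification into an isomorphism $Y|_{\Ga_{E,\Sg}}\simeq R\Ga(K,\bZ_\ell)$.

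It remains to check that this lift does not depend on our choices. It is unchanged if we enlarge $\mathbf f$ or the finite set of relevant residual eigensystems, and enlarging $\Sg$ inflates it. Adding further sets $A_i$ does not change it either, since the smaller cube is a face of the larger one.

Now suppose we have two choices of ultrafilter and blocks. Everything above works with sequences indexed by pairs $(N,N')$, with the product ultrafilter and with $\min(N,N')$ in place of $N$. Pulling back either choice along its projection gives the same lift as before. The two families of blocks are disjoint for almost all $(N,N')$, so their union is a third choice that contains both. This gives an isomorphism between the two lifts. Applying the argument to three choices shows that these isomorphisms are transitive.
\end{proof}

Restricting along $\Ga^{[\mu]}\ra\Pi_\Sg$ gives Theorem A.

\subsection{}
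Next, we prove Theorem B. Enlarge $\Sg$ so that it serves for both levels and $g$ lies in $K_p$ for $p\notin\Sg$. Use the same blocks at both levels, and let the relevant eigensystems be those coming from either level. The map $\Sh_{K'}\ra\Sh_K$ extends to a finite \'etale map of the models. Pullback and trace therefore give morphisms between the diagrams $(C_J)$ for the two levels, and hence between the modules $H_{J,N}$.

These morphisms commute with the spherical Hecke operators and with the $x_{\vp,g}$. By \ref{ss:lattices}, they extend to $\Pi$-equivariant morphisms of the $H^+_{J,N}$. The constructions in \ref{ss:reconstruct}, \ref{ss:hartogs}, and \ref{ss:main} are functorial for such morphisms, and this gives the required lifts.\qed

\subsection{}
Finally, we prove Theorem C. Let $g$ be a good Frobenius above $p$. For almost all $N$, none of the auxiliary primes equals $p$. By the naturality in Theorem \ref{ss:local}, the operator $y_{\vp,g}$ is an endomorphism of the diagram $(C_J\otimes\cO)$, with its Galois action forgotten. By Theorem \ref{ss:rational}, it acts on every $H_{J,N}\otimes\cO$ as the element $g$ of the $\vp$-th factor of $\Pi$. The two therefore induce the same endomorphism of $\cR_A((H_J)_J)\otimes\cO$. The zigzag in Theorem \ref{ss:reconstruct} is natural for such endomorphisms, so they agree on $H^i(K,\bZ_\ell)\otimes\cO$ for all $i$. In particular, $y_{\vp,g}$ preserves $H^i(K,\bZ_\ell)$.\qed

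\end{document}
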